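\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Floc}{\mathcal{F}_{\mathrm{loc}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title{Gradient Estimates for the Heat Semigroup\\ and Carnot Tangent Cones}
\author{Claude}
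\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse to the gradient inequality
\[
|\nabla P_tf|\le K\,P_t(|\nabla f|)
\]
for the heat semigroup on nilpotent Lie groups. Suppose that a doubling metric measure space of dimension at most $Q$, with linear heat flow, satisfies this inequality and its analogues for derivatives of orders $2,\dots,k$, with arbitrary constants. If $Q\le k(k+3)/2$, then at almost every point the tangent cone is unique and is a Carnot group. For every $Q>k(k+3)/2+1$ there is a counterexample. The proof constructs the group from the heat flow, and uses neither a manifold structure nor a splitting theorem.
\end{abstract}

\section{Introduction}

On a complete Riemannian manifold, the heat semigroup satisfies
\begin{equation}\label{li}
|\nabla P_tf|\le K\,P_t(|\nabla f|)
\end{equation}
with $K=1$ exactly when the Ricci curvature is nonnegative; see \cite{Bak}. H.-Q. Li \cite{Li} discovered that (\ref{li}) survives, with a larger $K$, on the Heisenberg group $\mathbb H_1$, which has no lower Ricci bound. Driver and Melcher \cite{DM} had treated powers $p>1$ of the gradient, and further proofs were given in \cite{BBBC}. Eldredge \cite{El} extended (\ref{li}) to H-type groups and raised the problem of general nilpotent groups. Baudoin and Yang \cite{BY} have now solved it, and have shown that on doubling spaces (\ref{li}) is equivalent to a Li--Yau inequality.

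Much of the interest in (\ref{li}) comes from the hope that it can serve as a curvature bound for Riemannian and sub-Riemannian spaces at once; see \cite{AS,Ste}, and \cite{BMR} for another approach. A Ricci bound, however, also determines the infinitesimal structure of a space. Cheeger and Colding \cite{CC} proved that Ricci limit spaces have unique Euclidean tangent cones almost everywhere, and Mondino and Naber \cite{MN} proved this for finite-dimensional RCD spaces. These proofs rest on the splitting theorem, which needs $K=1$ and fails on $\mathbb H_1$. The sub-Riemannian counterpart, due to Mitchell \cite{Mi} (see also \cite{Bel}), produces Carnot groups, but it starts from smooth vector fields on a manifold. Le Donne \cite{LD} showed that a doubling geodesic space whose tangent cones are unique has Carnot tangents almost everywhere. There uniqueness is the hypothesis. It does not follow from a Poincar\'e inequality, even on a topological manifold, as Eriksson-Bique and Le Donne \cite{EL} have recently shown.

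The purpose of this article is to show that gradient inequalities with arbitrary constants do determine the infinitesimal structure, provided that one takes enough of them, and to find how many are needed. We supplement (\ref{li}) by its analogues of orders $2,\dots,k$. For $k=2$ the added inequality is the Hessian bound that normally comes from Bochner's formula. Theorem \ref{main} shows that in dimension $Q\le k(k+3)/2$ the tangent cone at almost every point is unique and is a Carnot group. Theorem \ref{sharp} shows that this is false when $Q>k(k+3)/2+1$. Thus about $\sqrt{2Q}$ inequalities are necessary and sufficient. We do not settle the remaining interval of length one. Theorem \ref{main} also has a form with no restriction on $Q$, which yields the Euclidean tangents of compact RCD spaces. So the Riemannian and the sub-Riemannian statements come from one argument.

The proofs of (\ref{li}) in \cite{BBBC,El}, like the argument of \cite{DM}, begin with the fact that right-invariant vector fields commute with $P_t$. We use this fact in the opposite direction. We construct polynomials on a tangent cone, use them to write down vector fields that commute with $P_t$, and integrate these fields to a group by a theorem of Nelson \cite{Ne}. Obtaining a group from functions of polynomial growth is in the spirit of Kleiner's proof of Gromov's theorem \cite{Kl}.

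\section{Definitions and notation}

Let $M$ be a locally compact separable metrizable space with more than one point, and $m$ a Radon measure of full support. Let $\mathcal E(f,g)=\int\Gamma(f,g)\,dm$ be a strongly local regular Dirichlet form with domain $\F$, generator $L$ and semigroup $P_t$. Write $|\nabla f|=\Gamma(f,f)^{1/2}$. We assume that the intrinsic distance
\[
d(y,z)=\sup\{f(y)-f(z): f\in\Floc\cap C(M),\ |\nabla f|\le1\}
\]
is finite and complete and induces the topology. Then $(M,d)$ is proper and geodesic. We write $f_B=\fint_Bf$ for a mean value, and $\lip f(y)=\limsup_{z\to y}|f(z)-f(y)|/d(y,z)$. Positive constants $c,C$ may change from line to line.

\begin{definition}
$M$ is a \emph{PI space of dimension at most $Q$} if, for all balls $B=B(y,r)$,
\begin{align}
m(B(y,R))&\le C(R/r)^Q\,m(B) &&(R\ge r),\label{vd}\\
\int_B|f-f_B|^2\,dm&\le Cr^2\int_B|\nabla f|^2\,dm &&(f\in\Floc),\label{pi}
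\end{align}
and if, for all Lipschitz $f$,
\begin{equation}\label{ch}
|\nabla f|=\lip f\quad\text{almost everywhere.}
\end{equation}
\end{definition}

Condition (\ref{ch}) says that $P_t$ is the heat flow of the metric measure space $(M,d,m)$. In the setting of \cite[Theorem C]{BY}, (\ref{pi}) follows from (\ref{vd}) and (\ref{li}).

We recall some standard consequences of (\ref{vd}) and (\ref{pi}); see \cite{St,Dav,KZ}. The compactly supported Lipschitz functions $\Lip_c$ are dense in $\F$, and $P_t1=1$. Solutions of the heat equation satisfy a scale-invariant interior H\"older estimate. The heat kernel satisfies
\begin{equation}\label{gauss}
p_t(y,z)\ge\frac{c\,e^{-Cd(y,z)^2/t}}{m(B(y,\sqrt t))},\qquad
|\partial_t^ip_t(y,z)|\le\frac{C_i\,e^{-cd(y,z)^2/t}}{t^i\,m(B(y,\sqrt t))}\quad(i\ge0).
\end{equation}
We use the kernel to define $P_tf$ and $LP_tf=\partial_tP_tf$ when $f$ has polynomial growth. Integration by parts against a function with Gaussian decay is justified by Lipschitz cutoffs and Caccioppoli's inequality. Summing the Poincar\'e and Caccioppoli inequalities over annuli gives, for $B=B(y,\sqrt t)$ and fixed $\kappa\ge1$,
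\begin{align}
P_t(|f-f_B|^2)(y)&\le Ct\,P_{Ct}(|\nabla f|^2)(y),\label{hpi}\\
P_{\kappa t}(|\nabla P_tf|^2)&\le Ct^{-1}P_{Ct}(f^2).\label{cacc}
\end{align}

We shall use the following compactness theorem of Kasue, which is proved in \cite{CMT}. Let pointed spaces $(M_\nu,o_\nu)$ satisfy (\ref{vd}) and (\ref{pi}) uniformly, with $m_\nu(B(o_\nu,1))=1$. A subsequence converges in the pointed measured Gromov--Hausdorff sense to a proper geodesic space $(M_\infty,d,m,o)$. The heat kernels converge locally uniformly to that of a strongly local regular Dirichlet form on $M_\infty$. Its intrinsic distance lies between $d$ and $Cd$, and it satisfies (\ref{vd}), (\ref{pi}) and their consequences above. It need not satisfy (\ref{ch}).

We regard all these spaces as subsets of one proper metric space. Functions $g_\nu$ converge \emph{weakly} to $g$ if they are bounded in $L^2$ on each ball and $g_\nu m_\nu\to gm$ vaguely. They converge \emph{strongly} if also $g_\nu^2m_\nu\to g^2m$ vaguely. The Rellich theorem holds: if $g_\nu$ and $|\nabla g_\nu|$ are bounded in $L^2$ on each ball, a subsequence converges strongly to some $g\in\Floc$. Here compactness comes from (\ref{pi}), and the energy is lower semicontinuous because $\mathcal E(g,g)=\sup_tt^{-1}\inner{g-P_tg}{g}$.

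A \emph{tangent cone} at $x$ is such a limit of rescalings $M_\nu$ of $M$, where $r_\nu\to0$ and
\[
o_\nu=x,\qquad d_\nu=d/r_\nu,\qquad m_\nu=m/m(B(x,r_\nu)),\qquad\Gamma^\nu=r_\nu^2\Gamma,\qquad P^\nu_t=P_{r_\nu^2t}.
\]
Every measured Gromov--Hausdorff tangent arises in this way.

A \emph{Carnot group} of step $s$ is a simply connected Lie group $G$ with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$, where $[V_1,V_j]=V_{j+1}$ and $V_s\ne0=V_{s+1}$, together with an inner product on $V_1$. An orthonormal basis of $V_1$ gives left-invariant fields $E_i$, the semigroup $P_t^G=\exp(t\sum E_i^2)$ and the Carnot--Carath\'eodory distance $d_G$. A ball $B_G(a,r)$ has Haar measure $cr^D$, where $D=\sum j\dim V_j$ is the \emph{homogeneous dimension}.

The space $M$ comes with no frame, so we take higher derivatives along gradient fields produced by the heat flow. Let
\[
\cV_t=\{\Gamma(P_th,\cdot\,): h\text{ is bounded and $1$-Lipschitz}\}.
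\]

\begin{definition}
Let $k\ge2$. We say that $M$ satisfies $\mathrm G(k)$ if there are $K,\kappa\ge1$ with the following property. Let $1\le j\le k$, $0<t\le1$ and $Y_1,\dots,Y_{j-1}\in\cV_t$, and let $f$ be bounded and Lipschitz. Then $g=Y_{j-1}\cdots Y_1P_tf$ belongs to $\Floc$, and
\begin{equation}\label{G}
|\nabla g|^2(y)\le Kt^{1-j}P_{\kappa t}(|\nabla f|^2)(y).
\end{equation}
For $j<k$ this is required almost everywhere. For $j=k$ it is required only \emph{in the mean}, that is, with the left side averaged over $B(y,\sqrt t)$.
\end{definition}

The case $j=1$ follows from (\ref{li}). In Section \ref{cons} we check that compact RCD spaces satisfy $\mathrm G(2)$, and that Carnot groups and compact sub-Riemannian manifolds satisfy every $\mathrm G(k)$. Our main theorem is the following.

\begin{theorem}\label{main}
Let $M$ be a PI space of dimension at most $Q$ which satisfies $\mathrm G(k)$. For almost every $x$ there is a Carnot group $G=G_x$, of step $s\le k$ and homogeneous dimension $D\le Q$, with these properties.
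\begin{enumerate}
\item Every tangent cone at $x$ admits a $1$-Lipschitz map $\pi:M_\infty\to G$ such that $\pi(o)=1$ and
\begin{equation}\label{inter}
P_t(\Phi\circ\pi)=(P_t^G\Phi)\circ\pi\qquad\text{for all bounded Borel }\Phi.
\end{equation}
\item If $s<k$, or if $Q\le D+k-1$, then $\pi$ is an isometry onto $G$ and carries $m$ to a Haar measure.
\end{enumerate}
In particular, if $Q\le k(k+3)/2$, then $G_x$ is the unique tangent cone at almost every $x$.
\end{theorem}

We prepare for the proof by choosing the points $x$. By the case $j=1$ of (\ref{G}), $\Lip(P_th)\le\sqrt K\Lip(h)$, so $\cV_t\subset\sqrt K\,\cV_\tau$ for $\tau\le t\le1$. Applying (\ref{G}) at time $t/2$ to $P_{t/2}f$, and then (\ref{cacc}), gives
\begin{equation}\label{G0}
|\nabla g|^2\le Ct^{-j}P_{Ct}(f^2),
\end{equation}
again in the mean when $j=k$.

Fix a countable subset of $\Lip_c$ which is dense in $\F$. Let $\cC$ be the span of its images under $P_t$, for rational $t\in(0,1]$. This space has a countable basis and is dense in $\F$. By Cheeger's theorem \cite{Ch} and (\ref{ch}), $\Gamma(f,g)$ is the inner product of $df$ and $dg$ in a measurable bundle of bounded rank. The rank is positive, because distance functions have $\lip=1$. By density, the differentials of elements of $\cC$ span almost every fiber. So, up to a null set, $M$ is a countable union of Borel sets $M_0$ of the following kind. There are $u_1,\dots,u_n\in\cC$ such that the matrix $\Gamma(u_i,u_l)$ has an inverse $(g^{il})$ on $M_0$, and for all $f\in\Floc$,
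\begin{equation}\label{chart}
|\nabla f|^2=\sum_{i,l}g^{il}\,Y_if\,Y_lf\quad\text{a.e.\ on }M_0,\qquad\text{where }Y_i=\Gamma(u_i,\cdot\,).
\end{equation}
We fix one such set. The fields $Y_i$ are defined on all of $M$, and belong to $C\cV_t$ for all small $t$.

\begin{notation}
Let $T=\bigoplus_{j\ge0}T^j$ be the free associative algebra on $e_1,\dots,e_n$. For a word $\alpha$ of length $|\alpha|=j$, put $e_\alpha=e_{\alpha_1}\cdots e_{\alpha_j}$ and $Y^\alpha=Y_{\alpha_1}\cdots Y_{\alpha_j}$. Define $A(Y)$ for $A\in T$ by linearity.
\end{notation}

Choose Borel representatives of $Y^\alpha f$, for $|\alpha|\le k$, linearly in $f\in\cC$. For $1\le j\le k$ let
\[
R_j(y)=\{A\in T^1\oplus\dots\oplus T^j: A(Y)f(y)=0\text{ for all }f\in\cC\}.
\]
The orthogonal projection $\Pi_j(y)$ onto $R_j(y)$ is a Borel function of $y$. By (\ref{G0}), $Y^\alpha P_t$ is bounded in $L^2$ for small $t$. Approximation therefore shows that for every $A$ and every $\phi=P_\tau h$, with $h\in\Lip_c$ and $0<\tau\le1$,
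\begin{equation}\label{rel}
(\Pi_j(y)A)(Y)\phi(y)=0\quad\text{for almost every }y.
\end{equation}

Almost every $x\in M_0$ has the following properties.
\begin{enumerate}
\item[(i)] It is a Lebesgue point of $1_{M_0}$, of each $\Pi_j$, and of $Y^\alpha f$ for all $f\in\cC$ and $|\alpha|\le k$.
\item[(ii)] For $f\in\cC$ and $|\beta|<k$, the means $\fint_{B(x,r)}|\nabla Y^\beta f|^2$ stay bounded as $r\to0$.
\item[(iii)] For $\xi\in\R^n$, every blow-up of $\xi\cdot u$ at $x$ has Lipschitz constant at most $|\nabla(\xi\cdot u)|(x)$.
\end{enumerate}
For (iii) it is enough to treat rational $\xi$. By the theorems of Egorov and Lusin, almost every $x$ is a density point of a compact set on which $\lip(\xi\cdot u)$ is continuous and the limit defining it is uniform. Such a set becomes dense in every blow-up, and (\ref{ch}) gives (iii).

We fix such a point $x$. After a constant linear change of the $u_i$, which conjugates the projections $\Pi_j$, we may assume that $\Gamma(u_i,u_l)(x)=\delta_{il}$. Let
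\[
I_j\subset T^j\quad\text{be the set of degree $j$ components of elements of }R_j(x).
\]
The group $G$ will be built from the spaces $I_j$ alone, so it will not depend on the tangent cone.

\section{Proof of the main theorem}

Let $M_\infty$ be a tangent cone at $x$. Put $u_i^\nu=(u_i-u_i(x))/r_\nu$ and $Y_{i,\nu}=r_\nu Y_i=\Gamma^\nu(u_i^\nu,\cdot\,)$. Along a subsequence, $u^\nu$ converges to a map $v:M_\infty\to\R^n$, which is $1$-Lipschitz by (iii). Set
\[
X_i=\Gamma(v_i,\cdot\,).
\]
We begin by showing that these fields form an orthonormal frame in which the relations $I_j$ hold exactly.

Call a sequence of bounded Lipschitz functions $f_\nu$ on $M_\nu$ \emph{admissible} if it converges locally uniformly and $|f_\nu|\le C(1+d_\nu(x,\cdot))^C$. Every continuous function of polynomial growth on $M_\infty$ is the limit of an admissible sequence with compact supports.

\begin{lemma}\label{frame}
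Let $f_\nu$ be admissible with limit $f$, and let $t>0$.
\begin{enumerate}
\item[(a)] $Y_\nu^\alpha P_t^\nu f_\nu\to X^\alpha P_tf$ weakly if $|\alpha|\le k$. If $|\alpha|\le k-1$, the convergence is strong and the limit is in $\Floc$. If $|\alpha|\le k-2$, it is locally uniform. Moreover
\begin{equation}\label{Xest}
|X^\alpha P_tf|^2\le Ct^{-|\alpha|}P_{Ct}(f^2)
\end{equation}
almost everywhere if $|\alpha|<k$, and in the mean if $|\alpha|=k$.
\item[(b)] $X_iv_l=\delta_{il}$, and $|\nabla g|^2=\sum_i(X_ig)^2$ for $g\in\Floc$. Each $X_i$ is skew-symmetric on $\F$.
\item[(c)] $A(X)P_tf=0$ for all $A\in I_j$, $1\le j\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u_i=P_{t_0}h_i$ with $h_i$ bounded and Lipschitz. Then $u_i^\nu$ is the image under $P_t^\nu$ of $(P_{t_0-r_\nu^2t}h_i-u_i(x))/r_\nu$. By (\ref{gauss}) this function differs from $u_i^\nu$ by $O(r_\nu)$, so these functions form an admissible sequence with limit $v_i$. Also $L^\nu u_i^\nu=O(r_\nu)$. It follows that $P_tv_i=v_i$ for all $t$, so $Lv_i=0$ and $X_i$ is skew-symmetric.

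Let $a_\nu,b_\nu$ be images under $P_t^\nu$ of admissible sequences, with limits $a,b$. Let $\psi_\nu=P_\tau^\nu\psi_0$, where $\psi_0$ is Lipschitz with compact support in the ambient space, and let $\psi$ be its limit. We have
\[
2\int\psi_\nu\,\Gamma^\nu(a_\nu,b_\nu)\,dm_\nu=\int\big(a_\nu b_\nu L^\nu\psi_\nu-\psi_\nu a_\nu L^\nu b_\nu-\psi_\nu b_\nu L^\nu a_\nu\big)\,dm_\nu.
\]
By (\ref{gauss}), the right side converges to the same expression on $M_\infty$. By (\ref{G0}), the functions $\Gamma^\nu(a_\nu,b_\nu)$ have uniform polynomial growth. Since $\psi_0$ and $\tau$ are arbitrary,
\begin{equation}\label{weakG}
\Gamma^\nu(a_\nu,b_\nu)\to\Gamma(a,b)\quad\text{weakly.}
\end{equation}

Next suppose that $g_\nu\to g$ strongly, with $|\nabla g_\nu|$ bounded in $L^2$ on balls. We claim that $Y_{i,\nu}g_\nu\to X_ig$ weakly. Multiplying by a cutoff, we may assume that the supports are uniformly bounded. Then (\ref{weakG}) gives
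\[
\int\psi_\nu Y_{i,\nu}g_\nu\,dm_\nu=-\int g_\nu\big(Y_{i,\nu}\psi_\nu+\psi_\nu L^\nu u_i^\nu\big)\,dm_\nu\to-\int gX_i\psi\,dm=\int\psi X_ig\,dm,
\]
which proves the claim. Part (a) follows by induction on $|\alpha|$, using (\ref{G0}) with the Rellich and Arzel\`a--Ascoli theorems.

By (i), $Y_{i,\nu}u_l^\nu=\Gamma(u_i,u_l)$ tends to $\delta_{il}$ in measure on each ball. Let $\phi_\nu=P_t^\nu f_\nu$. By (\ref{chart}) and (i), the locally bounded functions $\Gamma^\nu(\phi_\nu,\phi_\nu)-\sum(Y_{i,\nu}\phi_\nu)^2$ tend to zero in measure. Since $k\ge2$, $Y_{i,\nu}\phi_\nu$ converges strongly. So (\ref{weakG}) gives $|\nabla P_tf|^2=\sum(X_iP_tf)^2$. Part (b) follows by density and locality.

For (c), take $f_\nu$ with compact support. Choose $A'\in R_j(x)$ with top component $A$. Multiplying (\ref{rel}) for $A'$ by $r_\nu^j$ gives
\[
|A(Y_\nu)\phi_\nu(y)|\le C\big(r_\nu+|\Pi_j(y)-\Pi_j(x)|\big)\sum_{|\alpha|\le j}|Y_\nu^\alpha\phi_\nu(y)|.
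\]
By (i) and (a), the right side tends to zero in $L^1$ on each ball.
\end{proof}

By (b), if $F$ and $X_iF$ lie in $\Floc$, and $F$, $X_iF$ and $X_i^2F$ have polynomial growth, then
\begin{equation}\label{gen}
\partial_tP_tF=P_t\sum_iX_i^2F.
\end{equation}

Call $F$ a \emph{polynomial of degree at most $j$} on $M_\infty$ if $X^\alpha F\in\Floc$ for all $\alpha$, and $X^\alpha F=0$ for $|\alpha|>j$. A function with zero gradient is constant. By downward induction, all $X^\alpha F$ are therefore locally Lipschitz with polynomial growth, and $F$ is determined by the numbers $X^\alpha F(o)$. By (\ref{gen}), $F=P_1\tilde F$ for the polynomial $\tilde F=\exp(-\sum X_i^2)F$. So Lemma \ref{frame}(c) gives
\begin{equation}\label{kill}
A(X)F=0\quad\text{for every polynomial $F$ and every }A\in I_j.
\end{equation}
The next lemma shows that these are the only constraints. The choice of scales in its proof is the usual one in blow-up proofs of Schauder estimates; compare \cite{Si}.

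\begin{lemma}\label{poly}
Let $1\le j\le k$, and let $\ell$ be a linear functional on $T^j$ which vanishes on $I_j$. There is a polynomial $F$ with $X^\alpha F=\ell(e_\alpha)$ for all $|\alpha|=j$.
\end{lemma}

\begin{proof}
Extend $\ell$ by zero to lower degrees. It then annihilates $R_j(x)$. Hence there is $f\in\cC$ with $Y^\beta f(x)=0$ for $1\le|\beta|<j$, and $Y^\alpha f(x)=\ell(e_\alpha)$ for $|\alpha|=j$. Write $f=P_{t_0}h$ with $h$ bounded and Lipschitz. Put $w(t)=P_{t_0+t}h-f(x)$ for $t\ge-t_0$, and
\[
\omega(r)=\sup\{|w(t,y)|: d(x,y)\le r,\ -\min(r^2,t_0)\le t\le0\}.
\]
By (i), (ii) and the Poincar\'e inequality summed over dyadic radii, for small $r$,
\begin{equation}\label{tele}
\fint_{B(x,r)}|Y^\beta w(0)|\le Cr\qquad(|\beta|=j-1).
\end{equation}

We claim that $\omega(r)\le Cr^j$ for all $r$. Suppose not. Since $w$ is bounded, we can nearly maximize $\omega(r)/r^j$ over $r\ge1/\nu$ and obtain $\rho_\nu\to0$ such that
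\[
\omega(\rho_\nu)/\rho_\nu^j\to\infty,\qquad\omega(r)\le2(r/\rho_\nu)^j\omega(\rho_\nu)\quad(r\ge\rho_\nu).
\]
Pass to a tangent cone along these scales; Lemma \ref{frame} applies to it too. By the H\"older estimate, a subsequence of $w(\rho_\nu^2t)/\omega(\rho_\nu)$ converges locally uniformly to a function $\bar w$, defined for all $t\in\R$ and not identically zero. It satisfies $\bar w(t+\tau)=P_\tau\bar w(t)$ and
\[
|\bar w(t,y)|\le2\max(1,d(o,y),|t|^{1/2})^j\qquad(t\le0).
\]
Apply Lemma \ref{frame}(a) to the admissible sequence at time $-1$. For $|\beta|=j-1$, (\ref{tele}) and $\rho_\nu^j/\omega(\rho_\nu)\to0$ give $X^\beta\bar w(0)=0$. For $|\beta|\le j-2$, uniform convergence shows that $X^\beta\bar w(0)$ vanishes at $o$. Thus $\bar w(0)=0$, and $\bar w(t)=0$ for $t\ge0$. On the other hand, writing $\bar w(t)=P_\tau\bar w(t-\tau)$ and using (\ref{gauss}) gives $\partial_t^i\bar w(t,y)=O(\tau^{j/2-i})$ as $\tau\to\infty$. So $\bar w$ is a polynomial in $t$, and it vanishes identically. This contradiction proves the claim.

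We return to the scales $r_\nu$. By the claim and the H\"older estimate, a subsequence of $r_\nu^{-j}w(-r_\nu^2)$ is admissible. Let $F$ be the image of its limit under $P_1$. For $|\alpha|=j$ we have $Y_\nu^\alpha(r_\nu^{-j}w(0))=Y^\alpha f$, which tends to $\ell(e_\alpha)$ by (i). Lemma \ref{frame}(a) finishes the proof.
\end{proof}

We can now define the group. By (\ref{kill}) and Lemma \ref{poly}, $I_j$ is exactly the set of $A\in T^j$ for which $A(X)$ annihilates all polynomials. Since the $X_i$ preserve polynomials,
\[
I=I_1\oplus\dots\oplus I_k\oplus\bigoplus_{j>k}T^j
\]
is a two-sided ideal. Also $I_1=0$, because $X_iv_l=\delta_{il}$. Let $\cU=T/I$, and let $\cU_+$ be its part of positive degree. Then $1+\cU_+$ is a simply connected nilpotent Lie group. Let $\mathfrak g\subset\cU_+$ be the Lie algebra generated by the $e_i$, which we declare orthonormal. The closed subgroup $G=\exp\mathfrak g$ is a Carnot group of step $s\le k$, and it depends only on $x$.

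\begin{lemma}\label{map}
There is a $1$-Lipschitz map $\pi:M_\infty\to G$, with $\pi(o)=1$, which satisfies (\ref{inter}) and
\begin{equation}\label{chain}
X_i(\Phi\circ\pi)=(E_i\Phi)\circ\pi\qquad(\Phi\in C^\infty(G)).
\end{equation}
For each $R$ we have
\begin{equation}\label{tube}
m\big(B(o,R)\cap\pi^{-1}B_G(a,\rho)\big)\le C_R\,\rho^D\qquad(a\in G,\ \rho>0).
\end{equation}
In particular $D\le Q$.
\end{lemma}

\begin{proof}
A polynomial $F$ of degree at most $k$ defines $J_F\in\cU^*$ by $J_F(A)=A(X)F(o)$. The map $F\mapsto J_F$ is injective. It is surjective by Lemma \ref{poly} and induction on the degree. So we may define $\pi(y)\in\cU$ by
\begin{equation}\label{defpi}
J_F(\pi(y))=F(y)\quad\text{for all such }F.
\end{equation}
Then $\pi$ is locally Lipschitz into $1+\cU_+$, $\pi(o)=1$, and the degree one component of $\pi$ is $\sum v_ie_i$. Since $J_{X_iF}(A)=J_F(Ae_i)$, we have $X_i\pi=\pi e_i$. By the chain rule, (\ref{chain}) holds for smooth $\Phi$ on $1+\cU_+$. If $\Phi$ comes from the manifold $(1+\cU_+)/G$, then $E_i\Phi=0$, so $\Phi\circ\pi$ is constant. Hence $\pi$ takes values in $G$.

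The distance $d_G(a,b)$ is the supremum of $\Phi(a)-\Phi(b)$ over smooth $\Phi$ with $\sum(E_i\Phi)^2\le1$. For these, $|\nabla(\Phi\circ\pi)|\le1$, so $\pi$ is Lipschitz into $(G,d_G)$. The image of a geodesic is therefore a horizontal curve. Its length is that of its projection to $V_1$. Since $v$ is $1$-Lipschitz, so is $\pi$.

For $\Phi\in C_c^\infty(G)$, (\ref{gen}) and (\ref{chain}) show that $P_\tau((P^G_{t-\tau}\Phi)\circ\pi)$ does not depend on $\tau$. This gives (\ref{inter}). Take $t=1$ and $\Phi=1_{B_G(a,\rho)}$ in (\ref{inter}), and evaluate at $o$. The heat kernel of $G$ is bounded, and $p_1(o,\cdot)$ is bounded below on $B(o,R)$, so (\ref{tube}) follows. Finally $c\rho^Q\le m(B(o,\rho))\le C\rho^D$ for $\rho\le1$.
\end{proof}

This proves the first part of Theorem \ref{main}. From now on we assume that $s<k$ or $Q\le D+k-1$. It remains to show that $\pi$ is injective. The difficulty is that we do not know that the $X_i$ generate flows; a priori $M_\infty$ could branch over $G$.

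\begin{notation}
We write $\Phi$ also for $\Phi\circ\pi$. Let $\cO$ be the algebra of smooth functions on $G$ all of whose left-invariant derivatives have polynomial growth. Put $\lambda=1+d_G(1,\pi)$, and define
\[
L^2_\sigma=\{f:\lambda^\sigma f\in L^2(M_\infty)\},\qquad\cR=\bigcap_{\sigma\in\R}L^2_\sigma,\qquad\cS=\bigcup_{t>0}P_t\cR.
\]
Let $H^0=\cR$ and $H^{j+1}=\{f\in\cR\cap\F:X_if\in H^j\text{ for all }i\}$. Let $H^{-1}$ be the space of linear functionals on $H^1$, and define $X_i:H^0\to H^{-1}$ by skew-symmetry. All these spaces $H^j$ are $\cO$-modules. Let $\mathfrak f\subset T$ be the free Lie algebra on the $e_i$, and let $\mathfrak n=\mathfrak f\cap I$, so that $\mathfrak g=\mathfrak f/\mathfrak n$.
\end{notation}

We have $\lambda(y)\le\lambda(z)(1+d(y,z))$. Integrating (\ref{Xest}) against $\lambda^{2\sigma}$ therefore shows that $X^\alpha P_t$ is bounded on every $L^2_\sigma$ for $|\alpha|\le k$. By (\ref{gauss}), so is $\partial_t^iP_t$. Thus $\cS\subset H^k$ is a dense subspace of $L^2$, invariant under $L$. On it $L=\sum X_i^2$.

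If $A\in\mathfrak f$ has degree $p$, $q\in\cO$, and $f,g\in H^{\max(p-1,1)}$, then
\begin{equation}\label{lie}
A(X)(qf)=qA(X)f+(A(E)q)f,\qquad\inner{A(X)f}{g}=-\inner{A(X)g}{f}.
\end{equation}
The first identity follows from (\ref{chain}) by taking commutators. The second follows by integration by parts, since the antiautomorphism $e_i\mapsto-e_i$ of $T$ acts on $\mathfrak f$ as $-1$.

The next lemma is the only place where the assumption on $s$ and $Q$ is used. When $s=k$ it supplies a relation of order $k+1$, one more than the number of derivatives we control. The argument is of Sard type: functions are too flat along the fibers of $\pi$ to vary much on a connected piece of a small fiber. The use of such pieces is related to the Lipschitz light maps of \cite{CK}.

\begin{lemma}\label{top}
If $A\in\mathfrak n$ is homogeneous of degree at most $s+1$, then $A(X)f=0$ in $H^{-1}$ for all $f\in\cS$.
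\end{lemma}

\begin{proof}
By continuity we may take $f=P_tf_0$ with $f_0\in\Lip_c$. Then $f$ is Lipschitz, and $|\nabla^kf|^2:=\sum_{|\alpha|=k}|X^\alpha f|^2$ is integrable. In degree at most $k$ the assertion is Lemma \ref{frame}(c). So assume that $A$ has degree $k+1$. Then $s=k$, and hence $Q\le D+k-1$.

\emph{Step 1: approximation by polynomials.} Let $\mathcal P$ be the space of restrictions to $G$ of the functionals in $\cU^*$ which vanish in degree $k$. It is finite-dimensional, and invariant under left translations and dilations. By (\ref{defpi}), $\mathcal P\circ\pi$ is the space of polynomials of degree less than $k$.

Let $B=B(y,\rho)$. For $j=k-1,\dots,0$ in turn, subtract from $f$ a polynomial of degree $j$ so that all derivatives of order $j$ of the remainder have mean zero on $B$. Lemma \ref{poly} allows this, since $I_j$ annihilates the remainder. Applying (\ref{pi}) $k$ times, we obtain $q_B\in\mathcal P$ with
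\begin{equation}\label{taylor}
\fint_B|f-q_B|^2\le C\rho^{2k}\fint_B|\nabla^kf|^2.
\end{equation}
We also have, for every $q\in\mathcal P$,
\begin{equation}\label{norm}
\|q\|^2:=\sup_{B_G(\pi(y),\rho)}q^2\le C\fint_B(q\circ\pi)^2.
\end{equation}
Indeed, let $\tau=\epsilon^2\rho^2$ with $\epsilon<1$. Equivalence of norms on $\mathcal P$, together with (\ref{inter}) and (\ref{gauss}), gives
\[
c\epsilon^{2k}\|q\|^2\le P^G_\tau(q^2)(\pi(y))=P_\tau(q^2\circ\pi)(y)\le C_\epsilon\fint_B(q\circ\pi)^2+Ce^{-c/\epsilon^2}\|q\|^2.
\]
A small fixed $\epsilon$ yields (\ref{norm}).

\emph{Step 2: approximation by local functions of $\pi$.} Fix $B_0=B(o,R)$, and let $\rho\le1/3$. Constants may now depend on $R$ and $f$, but not on $\rho$. Choose a smooth partition of unity $(\Phi_i)$ on $G$, with $\Phi_i$ compactly supported in $B_G(a_i,\rho)$ and $|E_l\Phi_i|\le C/\rho$, such that the balls $B_G(a_i,4\rho)$ have bounded overlap. Put
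\[
\Omega_i=B_0\cap\pi^{-1}B_G(a_i,\rho),\qquad\Omega_i'=B(o,R+1)\cap\pi^{-1}B_G(a_i,4\rho).
\]
Let $N_i$ be a maximal $\rho$-separated subset of $\Omega_i$. The balls $B(y,3\rho)$, $y\in N_i$, lie in $\Omega_i'$, have bounded overlap, and have measure at least $c\rho^Q$. By (\ref{tube}), $\#N_i\le C\rho^{D-Q}$. Setting $\epsilon_y^2=\fint_{B(y,3\rho)}|\nabla^kf|^2$, we get from the Cauchy--Schwarz inequality
\begin{equation}\label{count}
\Big(\sum_{y\in N_i}\epsilon_y\Big)^2\le C\rho^{D-2Q}\int_{\Omega_i'}|\nabla^kf|^2\,dm.
\end{equation}

Write $q_y=q_{B(y,3\rho)}$. Join $y,y'\in N_i$ by an edge if $d(y,y')<2\rho$. Apply (\ref{norm}) to $q_y-f(y)$ on $B(y,\rho)$, and to $q_y-q_{y'}$ on $B(y',\rho)$ for an edge $yy'$. With (\ref{taylor}) this gives
\[
|q_y(a_i)-f(y)|\le C\rho+C\rho^k\epsilon_y,\qquad|q_y(a_i)-q_{y'}(a_i)|\le C\rho^k(\epsilon_y+\epsilon_{y'}).
\]
For each connected component of this graph, take the union of the balls $B(y,\rho)$ over its vertices. These unions are disjoint open sets which cover $\Omega_i$. Summing the second estimate along a simple path, and using the first at the two ends, we see that the oscillation of $f$ on each of them is at most $C\rho+C\rho^k\sum_{N_i}\epsilon_y$. Replace $f$ on each by one of its values. The result is a locally constant function $c_i$ on $\Omega_i$. By (\ref{count}) and $m(\Omega_i)\le C\rho^D$,
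\[
\int_{\Omega_i}|f-c_i|^2\,dm\le C\rho^2m(\Omega_i)+C\rho^{2(k+D-Q)}\int_{\Omega_i'}|\nabla^kf|^2\,dm.
\]
Since $k+D-Q\ge1$, the sum over $i$ is at most $C\rho^2$.

Define $f_\rho=\sum_i\Phi_ic_i$ on $B_0$. Near each point it is a smooth function of $\pi$, so $A(X)f_\rho=0$. Moreover
\[
f_\rho-f=\sum_i\Phi_i(c_i-f),\qquad X_lf_\rho=\sum_i(E_l\Phi_i)(c_i-f).
\]
So $f_\rho\to f$ in $L^2(B_0)$ as $\rho\to0$, with $X_lf_\rho$ bounded in $L^2(B_0)$. Hence $X_lf_\rho\to X_lf$ weakly there.

\emph{Step 3: conclusion.} Write $A=\sum_le_lA_l$ with $A_l\in T^k$. Let $g\in H^k$ have compact support in $B_0$. By (\ref{lie}) and integration by parts,
\[
\inner{A(X)f}{g}=\sum_l\inner{A_l(X)g}{X_lf}=\lim_{\rho\to0}\sum_l\inner{A_l(X)g}{X_lf_\rho}=\lim_{\rho\to0}\inner{g}{A(X)f_\rho}=0.
\]
The left side is continuous in $g$ for the norm of $\F$. So it remains to see that compactly supported elements of $H^k$ are dense in $\F$. Consider $\beta(P_\tau g_0)$, where $g_0\in\Lip_c$ and $\beta$ is smooth and vanishes near $0$. It has compact support. It lies in $H^k$ by the chain rule, because $X^\alpha P_\tau g_0$ is bounded for $|\alpha|<k$. Letting $\beta$ tend to the identity with $0\le\beta'\le1$ and $\beta'\to1$ off $0$, and then letting $\tau\to0$, we obtain $g_0$ as a limit in $\F$.
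\end{proof}

We now introduce the right-invariant fields. Choose homogeneous $Z_a\in\mathfrak f$, beginning with $e_1,\dots,e_n$, whose images form a basis of $\mathfrak g$. The right-invariant field on $G$ determined by $Z\in\mathfrak g$ is $\sum_aq_aZ_a(E)$, with polynomial coefficients $q_a$. On $M_\infty$ we set
\[
\hat Z=\sum_aq_aZ_a(X).
\]
We use the same symbol for the field on $G$. That field is divergence free, so $\sum Z_a(E)q_a=0$. By (\ref{lie}), $\hat Z$ is therefore skew-symmetric on $H^{k-1}$. The matrix expressing the $\hat Z_a$ in terms of the $Z_a(X)$ is unipotent. Hence
\begin{equation}\label{span}
X_i=\sum_a\tilde q_{ia}\hat Z_a
\end{equation}
with polynomial coefficients. The operator $\hat ZP_t$ is bounded from $L^2_\sigma$ to $L^2_{\sigma-s}$ for every $\sigma$.

\begin{lemma}\label{commute}
For $f\in\cS$ we have $\hat ZP_tf=P_t\hat Zf$. The space $\cS$ is invariant under $\hat Z$, and $Z\mapsto-\hat Z$ is a representation of $\mathfrak g$ on $\cS$.
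\end{lemma}

\begin{proof}
For $f\in\cS$ we have, in $H^{-1}$,
\[
X_i\hat Zf-\hat ZX_if=\sum_a(E_iq_a)Z_a(X)f+\sum_aq_a\,[e_i,Z_a](X)f.
\]
Each $[e_i,Z_a]$ is a combination of the $Z_b$, with the structure constants of $\mathfrak g$, plus an element of $\mathfrak n$ of degree at most $s+1$. That element annihilates $f$, by Lemma \ref{top}. The total coefficient of each $Z_b(X)f$ vanishes, because left- and right-invariant fields commute on $G$. Thus $X_i\hat Zf=\hat ZX_if$.

For $f,g\in\cS$ we have $X_ig\in H^{k-1}\subset H^1$, and so
\[
\inner{\hat Zf}{Lg}=-\sum_i\inner{\hat ZX_if}{X_ig}.
\]
The right side is antisymmetric in $f$ and $g$. Therefore $\inner{\hat Zf}{Lg}=-\inner{\hat Zg}{Lf}=\inner{\hat ZLf}{g}$. It follows that $\inner{\hat ZP_\tau f}{P_{t-\tau}g}$ is constant in $\tau$, which is the first assertion. For $f\in\cR$ we now have $\hat ZP_{2t}f=P_t(\hat ZP_tf)\in\cS$.

By (\ref{span}), the span $\cO\cS$ is invariant under the $X_i$. So $\mathfrak f$ acts on it. By Lemma \ref{top} and (\ref{lie}), the elements of $\mathfrak n$ of degree at most $s+1$ act as zero. They generate the ideal $\mathfrak n$, so the action factors through $\mathfrak g$. With (\ref{lie}), this shows that operators $\sum q_aZ_a(X)$ have the same commutators as the corresponding fields on $G$. For right-invariant fields this is the last assertion.
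\end{proof}

In particular, $\hat ZP_t$ is skew-symmetric on $\cR$.

\begin{lemma}\label{rep}
There is a unitary representation $U$ of $G$ on $L^2(M_\infty)$ such that the generator of $U(\exp tZ)$ is the closure of $-\hat Z|_{\cS}$. For bounded Borel $\Phi$,
\begin{equation}\label{cov}
U(a)\,\Phi(\pi)\,U(a)^{-1}=\Phi(a^{-1}\pi).
\end{equation}
\end{lemma}

\begin{proof}
Nelson's theorem \cite[Theorem 5]{Ne} concerns a Lie algebra of skew-symmetric operators on a dense invariant domain. If the sum of the squares of a basis is essentially self-adjoint, then the closures of the operators generate a unitary representation of the simply connected group. We check this for $\Lambda=\sum\hat Z_a^2$ on $\cS$. As $\Lambda\le0$, it is enough to show that $(1-\Lambda)\cS$ is dense.

Let $h\in L^2$ be orthogonal to it, and put $g=P_{2t}h$. On $\cR$ we have $\Lambda P_{2t}=\sum(\hat Z_aP_t)^2$, and this operator is symmetric. It extends boundedly from $L^2$ to $L^2_{-2s}$. For $\phi\in\cR$,
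\[
\inner{\Lambda P_{2t}h}{\phi}=\inner{h}{\Lambda P_{2t}\phi}=\inner{h}{P_{2t}\phi}=\inner g\phi,
\]
so $\Lambda P_{2t}h=g$. For $\phi\in\cS$ and $\chi\in C_c^\infty(G)$,
\[
\inner{\Lambda\phi}{\chi^2\phi}=-\sum_a\|\chi\hat Z_a\phi\|_2^2-2\sum_a\inner{\chi\hat Z_a\phi}{\phi\hat Z_a\chi}\le\sum_a\|\phi\hat Z_a\chi\|_2^2.
\]
Take $\phi=P_{2t}h'$ and let $h'\in\cR$ tend to $h$. This gives $\|\chi g\|_2^2\le\sum\|g\hat Z_a\chi\|_2^2$. Dilating a fixed cutoff, we can arrange that $\chi\to1$ and $\|\hat Z_a\chi\|_\infty\to0$. Hence $g=0$ for all $t$, and $h=0$.

Let $\bar Z$ be the closure of $\hat Z|_{\cS}$. It is skew-adjoint, so it extends the skew-symmetric operator $\hat Z$ on $\cO\cS$. Hence any $\Phi\in C_c^\infty(G)$ preserves its domain, and $[\bar Z,\Phi]=\hat Z\Phi$. If $\Phi_t=\Phi(\exp(-tZ)\,\cdot\,)$, then $\partial_t\Phi_t=-\hat Z\Phi_t$. So $e^{t\bar Z}\Phi_te^{-t\bar Z}$ is constant in $t$. This proves (\ref{cov}) for such $\Phi$, and then for all bounded Borel $\Phi$.
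\end{proof}

Equation (\ref{cov}) says that $U$ and $\pi$ form a system of imprimitivity in the sense of Mackey. The next argument shows that its multiplicity is one.

\begin{lemma}\label{inj}
Every $f\in L^2(M_\infty)$ agrees almost everywhere with a Borel function of $\pi$, and $\pi$ is injective.
\end{lemma}

\begin{proof}
Suppose first that $f\in L^2$ vanishes outside $\pi^{-1}(C_0)$, with $C_0$ compact. By (\ref{cov}), $U(a)f$ vanishes outside $\pi^{-1}(aC_0)$. So
\[
\bar f=\int_GU(a)f\,da
\]
converges in $L^2_{-\sigma}$ for $\sigma>D$. Let $\phi\in\cR$. The integrable function $a\mapsto\inner{U(a)f}{P_t\phi}$ has the integrable $\hat Z$-derivative $\inner{U(a)f}{\hat ZP_t\phi}$. The integral of this derivative vanishes, so $\inner{\bar f}{\hat ZP_t\phi}=0$. By skew-symmetry, $\hat ZP_t\bar f=0$ for all $Z$. By (\ref{span}), $P_t\bar f$ has zero gradient, so it is constant. Letting $t\to0$, we find that $\bar f$ is constant.

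Now let $f\in L^2$ be arbitrary. For $\Psi\in C_c(G\times G)$ put
\[
f_\Psi=\int_G\Psi(\pi,a^{-1}\pi)\,U(a)f\,da\in L^2.
\]
If $\Psi=\Phi_1\otimes\Phi_2$, then (\ref{cov}) gives $f_\Psi=\Phi_1\overline{\Phi_2f}$, which is a multiple of $\Phi_1(\pi)$. Any $\Psi$ is a uniform limit of sums of such products, with supports in a fixed compact set. So every $f_\Psi$ is a function of $\pi$. For $\Psi(b,c)=\chi(b)\psi(bc^{-1})$ we have
\[
f_\Psi=\chi(\pi)\int_G\psi(a)U(a)f\,da.
\]
Let $\psi$ run through an approximate identity and let $\chi\to1$. This proves the first assertion.

If $f\in C_c(M_\infty)$, write $f=\Phi\circ\pi$ almost everywhere with $\Phi$ bounded. By (\ref{inter}), $P_tf=(P_t^G\Phi)\circ\pi$ at every point. Letting $t\to0$ shows that $f$ is constant on each fiber of $\pi$. Hence the fibers are points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first part is Lemma \ref{map}. For the second, let $\mu=\pi_*m$, which is $\sigma$-finite because $\pi$ is injective. By (\ref{inter}) and the symmetry of $P_t$, the measure $p_t^G(a,b)\,\mu(da)\,db$ is symmetric in $a$ and $b$. The kernel $p_t^G$ is positive and symmetric, so $\mu(da)\,db=da\,\mu(db)$. Thus $\mu$ is a Haar measure.

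Let $f\in\Lip_c(M_\infty)$ be $1$-Lipschitz, so that $|\nabla f|\le1$. By Lemma \ref{inj} we can write $f=\Phi\circ\pi$ and $X_if=\Phi_i\circ\pi$ almost everywhere. Testing against $C_c^\infty(G)\circ\pi$ shows that $E_i\Phi=\Phi_i$ as distributions. Since $\sum\Phi_i^2\le1$, convolution on the left shows that $\Phi$ has a $1$-Lipschitz representative. For this representative $f=\Phi\circ\pi$ everywhere, by continuity. Hence $d(y,z)\le d_G(\pi(y),\pi(z))$, and $\pi$ is an isometric embedding. Its image is closed and has full measure, so it is all of $G$.

Finally, if $s=k$, then $\dim V_1\ge2$ and
\[
D\ge2+2+3+\dots+k=1+k(k+1)/2.
\]
So $Q\le k(k+3)/2$ implies that $s<k$ or $Q\le D+k-1$.
\end{proof}

\section{The optimal dimension bound}

We now show that the bound $k(k+3)/2$ cannot be raised by more than one. The example is a Carnot--Carath\'eodory space defined by a rough vector field. Non-smooth sub-Riemannian manifolds of non-integer dimension with a Poincar\'e inequality were constructed in \cite{EL}. What matters here is that such a space can satisfy the gradient inequalities, in a dimension close to that of Theorem \ref{main}.

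\begin{theorem}\label{sharp}
Let $k\ge2$, $0<\theta<1$ and $Q=k(k+3)/2+1+\theta$. There is a PI space homeomorphic to $\R^{k+2}$, with $cr^Q\le m(B(y,r))\le Cr^Q$ for all balls, which satisfies $\mathrm G(k)$ and satisfies (\ref{li}) for all $t>0$. None of its tangent cones is bi-Lipschitz to a Carnot group.
\end{theorem}

\begin{proof}
For a sequence of phases $\varphi\in(\R/2\pi\mathbb Z)^{\mathbb Z}$, define $W_\varphi$ by $W_\varphi^{(i)}(0)=0$ for $i<k$ and
\[
W_\varphi^{(k-1)}(x)=\sum_{l\in\mathbb Z}2^{-l\theta}\big(\sin(2^lx+\varphi_l)-\sin\varphi_l\big).
\]
These functions form a compact subset of $C^{k-1}_{\mathrm{loc}}(\R)$. Put $w_\varphi(x)=(1,x,\dots,x^{k-1},W_\varphi(x))$. Let $M_\varphi$ be $\R_x\times\R_z^{k+1}$, with Lebesgue measure and
\[
|\nabla f|^2=(\partial_xf)^2+(w_\varphi(x)\cdot\nabla_zf)^2.
\]
All constants below are independent of $\varphi$.

\emph{Scaling.} If $r$ is an integer power of $2$, then $W_\varphi(x_0+rx)$ equals $r^{k-1+\theta}W_{\varphi'}(x)$ plus a polynomial of degree less than $k$, for some $\varphi'$. Thus
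\[
w_\varphi(x_0+rx)=Aw_{\varphi'}(x),\qquad A=A_0\operatorname{diag}(1,r,\dots,r^{k-1},r^{k-1+\theta}),
\]
where $A_0$ is unipotent and locally bounded in $x_0$. The map $(x,z)\mapsto(x_0+rx,z_0+rAz)$ sends the two fields of $M_{\varphi'}$ to $r$ times those of $M_\varphi$. Its Jacobian is $r^Q$. It therefore suffices to prove each estimate at the origin and at unit scale.

\emph{Volume.} Let $\psi$ be a Schwartz function with $\hat\psi$ supported in $(1/2,2)$ and $\hat\psi(1)=1$. Then $|\int W_\varphi^{(k-1)}(2^{-l}x)\psi(x)\,dx|=2^{-l\theta-1}$. If $W_\varphi^{(k-1)}$ were constant on $[-1,1]$, this integral would decay faster than any power of $2^{-l}$. So the components of $w_\varphi$ are linearly independent on $[-1,1]$. By compactness, there are intervals $J_0,\dots,J_k\subset[-1,1]$ of length $c$, depending on $\varphi$, such that
\[
|\det(w_\varphi(x_0),\dots,w_\varphi(x_k))|\ge c\qquad(x_i\in J_i).
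\]
Every bounded displacement in $z$ is thus a bounded combination of the $w_\varphi(x_i)$. Moving to each $x_i$ in turn, we can reach any point of the unit cube by a horizontal path of bounded length. Conversely, paths of bounded length stay in a bounded cube. By scaling, the Carnot--Carath\'eodory distance $d$ is proper and induces the usual topology, and balls have measure comparable to $r^Q$. Scaling also gives $d(y,y')\le C|y-y'|^{1/(k+\theta)}$ on bounded sets.

\emph{Poincar\'e inequality.} Let $f$ be smooth, and let $\bar f(z)$ be its mean over $x\in[-1,1]$. We use $L^2$ norms on fixed cubes, those on the right being larger. For bounded $x$ we have $\|f(x,\cdot)-\bar f\|\le C\|\nabla f\|$. Choose $x_i\in J_i$ with $\|(w_\varphi\cdot\nabla_zf)(x_i,\cdot)\|\le C\|\nabla f\|$. Then
\[
\|\bar f(\cdot+\tau w_\varphi(x_i))-\bar f\|\le C\|\nabla f\|
\]
for bounded $\tau$. The same bound follows for every bounded translation. Averaging over translations gives (\ref{pi}) with a larger ball on the right. In a doubling geodesic space this implies (\ref{pi}); see \cite{HK}. The fields are $C^1$, so $d$ is the intrinsic distance and (\ref{ch}) holds, by \cite[Section 11]{HK} and \cite{Ch}.

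\emph{Gradient inequalities.} Let $f$ be bounded and Lipschitz, $B=B(0,1)$, and $b(t)=P_tf-f_B$. Put $\Theta=(P_C(|\nabla f|^2)(0))^{1/2}$ with $C$ large. By (\ref{hpi}) and (\ref{gauss}), $|b|\le C\Theta$ on the unit cube for $1/2\le t\le5$. The heat equation is invariant under translations in $t$ and $z$, and its H\"older estimate holds in the Euclidean metric by the comparison above. Apply this estimate repeatedly to fractional difference quotients in $t$ and $z$. Each application gains a fixed H\"older exponent. So on a smaller cylinder every derivative of $b$ in $t$ and $z$ is continuous and bounded by a multiple of $\Theta$. Each of these derivatives solves
\[
\partial_x^2b=\partial_tb-(w_\varphi\cdot\nabla_z)^2b,
\]
whose coefficients are $C^{k-1}$. Hence $b(t)$ has Euclidean $C^k$ norm at most $C\Theta$ near the origin, for $1\le t\le4$. In particular, the fields in $\cV_t$ have coefficients bounded in $C^{k-1}$ there. Thus $Y_{j-1}\cdots Y_1b(t)$ has $C^1$ norm at most $C\Theta$ for $j\le k$. By scaling, (\ref{G}) holds pointwise for all $j\le k$ and all $t>0$.

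By (\ref{G0}) and approximation, $\|\nabla P_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$ for all $t>0$. On a doubling space this implies (\ref{li}), by \cite[Theorem C, (iii)$\Rightarrow$(v)]{BY}.

Finally, the volume bounds pass to tangent cones. These therefore have Hausdorff dimension $Q$, whereas the Hausdorff dimension of a Carnot group is an integer.
\end{proof}

\section{Consequences and possible extensions}\label{cons}

\begin{corollary}\label{cor}
Let $M$ be a PI space of dimension at most $Q$ which satisfies $\mathrm G(k)$.
\begin{enumerate}
\item If $Q\le k(k+3)/2$, then $\lim_{r\to0}\log m(B(x,r))/\log r$ exists and is an integer for almost every $x$.
\item If $k=2$ and $Q\le5$, the tangent cone at almost every point is unique, and is a Euclidean space, $\mathbb H_1$ or $\mathbb H_1\times\R$.
\item For any $Q$, the set where $G_x$ is abelian is, up to a null set, a countable union of sets bi-Lipschitz to subsets of Euclidean spaces. If $Q<4$, this set has full measure.
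\end{enumerate}
\end{corollary}

\begin{proof}
In the first case $m(B(x,2r))/m(B(x,r))\to2^D$. The second case lists the Carnot groups with $D\le5$. If $G_x$ is abelian, then $s=1<k$, so every blow-up $v=\pi$ of the normalized chart is an isometry. Hence $\liminf_{y\to x}|u(y)-u(x)|/d(x,y)>0$. For an integer $p$, consider the points $x\in M_0$ at which this ratio is at least $1/p$ whenever $0<d(x,y)<1/p$. The map $u$ is bi-Lipschitz on any set of such points with diameter less than $1/p$. Finally, a nonabelian Carnot group has $D\ge4$.
\end{proof}

The hypotheses hold in both of the classical settings.

\emph{Sub-Riemannian manifolds.} Let smooth fields $V_a$ satisfy H\"ormander's condition on a closed connected manifold with a smooth positive measure, and put $|\nabla f|^2=\sum(V_af)^2$. This is a PI space \cite{NSW,Je,HK}. The derivatives $V^\alpha p_t$ satisfy Gaussian bounds with a factor $t^{-|\alpha|/2}$ \cite{JS}. Subtracting a constant from $f$ and using (\ref{hpi}) gives
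\[
|V^\alpha P_tf|^2\le Ct^{1-|\alpha|}P_{Ct}(|\nabla f|^2)\qquad(|\alpha|\ge1,\ t\le1).
\]
Since $\Gamma(P_th,\cdot\,)=\sum(V_aP_th)V_a$, the Leibniz rule gives $\mathrm G(k)$ for every $k$. The same argument applies to Carnot groups, by \cite{VSC}. Taking $k$ large, we recover the almost everywhere form of Mitchell's theorem.

\emph{RCD spaces.} Let $M$ be an $\mathrm{RCD}(K',N)$ space with $N<\infty$, which is compact or has $K'=0$. It is a PI space, and the case $j=1$ of (\ref{G}) is the Bakry--\'Emery estimate \cite{AGS}. Let $a=P_th$, $b=P_tf$ and $B=B(y,\sqrt t)$. The calculus of \cite{Gi}, with the cutoff functions of \cite{MN}, gives
\begin{gather*}
|\nabla\Gamma(a,b)|\le|\operatorname{Hess}a||\nabla b|+|\nabla a||\operatorname{Hess}b|,\\
\fint_B|\operatorname{Hess}b|^2\le C\fint_{2B}\big((Lb)^2+t^{-1}|\nabla b|^2\big).
\end{gather*}
By (\ref{gauss}) and (\ref{hpi}), the last expression is at most $Ct^{-1}P_{Ct}(|\nabla f|^2)(y)$. The same holds for $a$, and $\mathrm G(2)$ follows. Moreover
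\[
[Y_i,Y_l]f=\operatorname{Hess}u_l(\nabla u_i,\nabla f)-\operatorname{Hess}u_i(\nabla u_l,\nabla f)
\]
is a combination of the $Y_pf$ on $M_0$. So $[e_i,e_l]\in I_2$, and $G_x$ is abelian. Theorem \ref{main} and Corollary \ref{cor} thus give the unique Euclidean tangents and the rectifiability proved in \cite{MN}.

Like a Ricci bound, the inequalities are inherited by limits.

\begin{proposition}
Let PI spaces $M_\nu$ satisfy (\ref{vd}), (\ref{pi}) and $\mathrm G(k)$ with uniform constants. Then every limit Dirichlet form satisfies $\mathrm G(k)$, possibly with larger constants.
\end{proposition}

\begin{proof}
Extend bounded Lipschitz functions $f,h_1,\dots,h_{j-1}$ from $M_\infty$ to the ambient space. Repeat the proof of Lemma \ref{frame}(a) with $P_t^\nu h_i$ in place of $u_i^\nu$; the functions $L^\nu P_t^\nu h_i$ converge locally uniformly. It shows that the functions $g_\nu$ in (\ref{G}) converge strongly to $g\in\Floc$. A cutoff, (\ref{pi}) and lower semicontinuity give $\int_B|\nabla g|^2\,dm\le C\liminf\int_{2B}|\nabla g_\nu|^2\,dm_\nu$ for every ball $B$. So (\ref{G0}) passes to the limit, by Lebesgue differentiation when $j<k$. Apply it to $f-f_{B(y,\sqrt t)}$ and use (\ref{hpi}).
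\end{proof}

Two questions remain. The first is whether tangent cones must be Carnot groups when $k(k+3)/2<Q\le k(k+3)/2+1$. Only Lemma \ref{top} would need to be improved. The second is whether a natural noncollapsing assumption gives control of the exceptional set beyond its having measure zero, as it does under a Ricci bound. Our proof uses Lebesgue points throughout and gives no information about that set.

\end{document}
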